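\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\begin{document}
\title{Fundamental groups of Berkovich spaces and their representations
in real Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a connected smooth projective variety over a complete discretely
valued field $k$. Its Berkovich space $X^\an$ has the homotopy type of a finite
complex. If $X$ has a strictly semistable model, this is the dual complex of the
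special fibre ([Be], [HL]; see [P] for a survey). For a degeneration of complex
varieties, a representation of $\Gamma=\pi_1(X^\an)$ is therefore a local system
on the singular fibre which is trivial on each component. To ask which groups
$\Gamma$ arise is the non-archimedean form of Serre's question on fundamental
groups of projective manifolds. Curves give free groups, abelian varieties give
free abelian groups, and quotients of Drinfeld's half spaces give cocompact
lattices in $PGL_n(\mathbb Q_p)$ [Mu]. Any restriction has to come from the
smoothness of $X$, since every finitely presented group is the fundamental group
of the dual complex of a projective normal crossing variety [KK].

Over $\C$, some of the strongest restrictions come from harmonic maps and
non-abelian Hodge theory ([Co], [CT], [S]), and lattices in real semisimple Lie
groups are the traditional test case. Much less is known for $X^\an$. Cartwright
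[C2] showed that a closed surface of negative Euler characteristic is not the
dual complex of a semistable degeneration. This concerns the complex itself, in
dimension two. As far as we know, it has remained open which real lattices occur
as $\Gamma$, for example whether $SL_3(\mathbb Z)$ or a cocompact lattice in
$SU(2,1)$ does. We answer this question up to commensurability, in every
dimension and residue characteristic and with no assumption on the reduction of
$X$. Only the products of free groups occur (Thm.~1).

The answer comes from a non-abelian Hodge correspondence for $\Gamma$, whose
shape can be seen for curves. There the dual complex is a graph, and a
representation in a real reductive group $G$ is given by arbitrary elements
$g_e\in G$ on the edges. Write $g_e=\exp(A_e)u_e$ in polar form. Replacing $A_e$
by $sA_e$ and letting $s$ tend to $0$ deforms the representation into a maximal
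compact subgroup $K$. In higher dimension each triangle imposes a relation, and
in general the scaling destroys it. We show that it survives in a harmonic gauge:
the Hodge index theorem on the components of the special fibre forces the $A_e$
around each triangle to commute. As a result, the whole $G$-character variety of
$\Gamma$ is described by representations in $K$ and their cup products, and it
retracts onto the $K$-character variety. In particular rigid representations have
bounded image (Thm.~2\,a--c). For complex projective manifolds, by contrast,
rigid representations are variations of Hodge structure and often unbounded. The
same computation shows that maps from $X^\an$ to closed negatively curved
manifolds factor, up to homotopy, through graphs (Thm.~2\,d).

For degenerations over $\C$ we then add harmonic maps to buildings. If the
components of the singular fibre have no first cohomology, rigid representations
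of $\Gamma$ even have finite image (Thm.~3). Drinfeld's examples show that this
fails in positive residue characteristic.

\medskip
{\bf Remark}\quad Summing local inequalities over the vertices of a complex is
Garland's method [G]. It was extended to nonpositively curved targets by Wang [W]
and by Izeki and Nayatani [IN]. The local intersection matrices that we put into
it, with the triple point formula and the Hodge index condition, are those of
Cartwright's tropical surfaces [C1]. The retraction of character varieties was
proved for free groups by Florentino and Lawton [FL]. The boundedness step in
Thm.~3 is that of Jost and Zuo [JZ, proof of Theorem 2], which builds on [LR]; we
use it in the quasi-projective form proved in [CDY].

\section{Results and proofs}

We keep $k$ and $X$ as above.

\medskip
{\bf Theorem 1}\quad {\sl Let $\Lambda$ be a lattice in a connected semisimple
real Lie group with trivial centre and without compact factors. Then $\Lambda$ is
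commensurable with $\pi_1(X^\an)$ for some $X$ over $k$ if and only if it is
commensurable with a product of free groups.}

\medskip
Two groups are called commensurable if they have isomorphic subgroups of finite
index. The lattices that occur are thus, virtually, the products of non-uniform
lattices in $PSL_2(\R)$. We deduce Theorem 1 from Theorem 2 and the following
vanishing theorem.

\medskip
{\bf Theorem} (Margulis [Ma, Chapter IX])\quad {\sl If $\Lambda$ as above is
irreducible and the Lie group has real rank at least two, then
$H^1(\Lambda,\fg)=0$ for the adjoint representation $\fg$.}

\medskip
Let $G$ be the group of real points of a reductive algebraic group over $\R$, not
necessarily connected. This includes the complex reductive groups. Realize $G$ as
a matrix group stable under transposition, with Cartan decomposition
$\fg=\fk\oplus\fp$, $G=\exp(\fp)K$, and inner product $\operatorname{tr}(xy^t)$.
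Then $G/K$, with base point $o$, is a Hadamard manifold, and
$\langle R(x,y)y,x\rangle=-|[x,y]|^2$ for $x,y\in\fp$.

Let $\Gamma$ be finitely generated. A representation whose image has reductive
Zariski closure has a closed conjugacy class in $\Hom(\Gamma,G)$ [R]. The closure
of any class contains exactly one closed class. This defines a map from
$\Hom(\Gamma,G)$ onto the set $M(\Gamma,G)$ of closed classes, and the quotient
topology on $M(\Gamma,G)$ is Hausdorff [RS]. We call a representation {\sl rigid}
if its class is open in $\Hom(\Gamma,G)$. By Weil's criterion this holds when
$H^1(\Gamma,\fg)=0$. For $u:\Gamma\to K$ we write $\fk_u$ and $\fp_u$ for the
adjoint $\Gamma$-modules.

\medskip
{\bf Theorem 2}\quad {\sl Let $\Gamma$ be a subgroup of finite index in
$\pi_1(X^\an)$.

{\bf a)} There is a bijection between $M(\Gamma,G)$ and the set of $K$-conjugacy
classes of pairs $(u,\alpha)$ with
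\[
u\in\Hom(\Gamma,K),\qquad \alpha\in H^1(\Gamma,\fp_u),\qquad
[\alpha\cup\alpha]=0\ \mbox{ in } H^2(\Gamma,\fk_u).
\]
The pair $(u,0)$ corresponds to the representation $u$.

{\bf b)} The maps $(u,\alpha)\mapsto(u,s\alpha)$, $0\le s\le1$, form a strong
deformation retraction of $M(\Gamma,G)$ onto $M(\Gamma,K)=\Hom(\Gamma,K)/K$.

{\bf c)} A rigid representation with closed class is conjugate into $K$. If
$\Gamma$ has property (T), then every finite-dimensional real or complex
representation of $\Gamma$ has relatively compact image.

{\bf d)} Let $N$ be a Hadamard manifold with everywhere negative sectional
curvature. Let $\rho:\Gamma\to\operatorname{Isom}(N)$ have discrete image and fix
no point at infinity. Then $\rho$ factors through a finitely generated virtually
free group. Every continuous map from $X^\an$ to a closed negatively curved
manifold is homotopic to one which factors through a graph.}

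\medskip
For the last theorem, let $f:\cX\to S$ be a projective morphism with connected
fibres from a smooth complex variety onto a smooth algebraic curve. Suppose that
$X_0=f^{-1}(0)$ is a reduced simple normal crossing divisor, with components
$D_v$ and dual complex $\Delta$. Then $\Gamma=\pi_1(\Delta)$ equals
$\pi_1(X^\an)$, where $X$ is the generic fibre over $\C((t))$. It is also a
quotient of $\pi_1(X_t)$ for a nearby smooth fibre $X_t$. If a complex
representation of rank $m$ has determinant of finite order $r$, we take rigidity
to refer to $G=\{g\in GL_m(\C):(\det g)^r=1\}$.

\medskip
{\bf Theorem 3}\quad {\sl In this situation, let $\rho:\Gamma\to GL_m(\C)$ be
irreducible with determinant of finite order.

{\bf a)} If $\rho$ is rigid as a representation of $\pi_1(X_t)$, then it has
finite image.

{\bf b)} Suppose that $b_1(D_v)=0$ for all $v$. If $\rho$ is rigid as a
representation of $\Gamma$, then it has finite image. Consequently, if $\Gamma$
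has property (T), all its finite-dimensional complex representations have finite
image. In particular $\Gamma$ is not a lattice in $PGL_n(\mathbb Q_p)$,
$n\ge3$.}

\medskip
{\bf Remark 1}\quad The special fibres in Drinfeld's examples have rational
components, so b) separates residue characteristic $0$ from residue
characteristic $p$. We do not know whether the hypothesis on $b_1$ can be
dropped. For cohomologically rigid $\rho$, part a) also follows from
Theorem 2\,c) and [EG].

\medskip
{\sl Proof of Theorem 1}\quad A product of Mumford curves with split reduction
retracts onto the product of their dual graphs [Be]. Hence products of free
groups occur.

Conversely, pass to subgroups of finite index and assume that
$\Gamma=\Lambda_1\times\dots\times\Lambda_l$ has finite index in $\pi_1(X^\an)$,
where $\Lambda_i$ is an irreducible lattice in a factor $G_i$ of the Lie group.
By Borel's theorem $\Lambda_i$ is Zariski dense in $G_i$. Let
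$\rho_i:\Gamma\to G_i\subset\operatorname{Aut}(\fg_i)$ be the projection. Its
class is closed. If $G_i$ had rank at least two, Margulis' theorem would give
\[
H^1(\Gamma,\fg_i)=H^1(\Lambda_i,\fg_i)\oplus
\Hom(\Gamma/\Lambda_i,\fg_i^{\Lambda_i})=0 .
\]
Then $\rho_i$ would be rigid and unbounded, contrary to Theorem 2\,c). So $G_i$
has rank one. By Theorem 2\,d), $\rho_i$ factors through a virtually free group.
Since $\rho_i$ is injective on $\Lambda_i$, the group $\Lambda_i$ is virtually
free. \hfill$\Box$

\medskip
{\sl Proof of Theorem 2}\quad We first isolate what is needed from algebraic
geometry. Let $\Delta$ be a finite connected $\Delta$-complex in which the
vertices of each simplex are distinct. Write $V$ for its set of vertices, $E_v$
for the set of oriented edges leaving $v$, and $\bar e$ for the reverse of $e$.
A {\sl polarization} of $\Delta$ consists of numbers $d(e)=d(\bar e)>0$ for the
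edges, numbers $a(\sigma)>0$ for the triangles, and a real symmetric matrix
$(c(e,e'))_{e,e'\in E_v}$ for each vertex, subject to three conditions.
\begin{itemize}
\item[(P1)] For $e\ne e'$, $c(e,e')$ is the sum of $a(\sigma)$ over the triangles
having $e$ and $e'$ as sides.
\item[(P2)] $c(e,e)+c(\bar e,\bar e)=-\sum_{\sigma\supset e}a(\sigma)$.
\item[(P3)] If $x\in\R^{E_v}$ and $\sum_e d(e)x_e=0$, then
$\sum_{e,e'}c(e,e')x_ex_{e'}\le0$. Equality implies
$\sum_{e'}c(e,e')x_{e'}=0$ for all $e\in E_v$.
\end{itemize}

{\bf Claim 1}\quad {\sl $X^\an$ is homotopy equivalent to a polarized complex.}

\medskip
{\sl Proof of Claim 1}\quad Replacing $k$ by $H^0(X,\mathcal O_X)$, we may assume
that $X$ is geometrically connected. Put $n=\dim X\ge1$. We use de Jong's
equivariant alterations in Gabber's form ([dJ], [V, Proposition 4.4.1],
[Z, \S3]). They provide a projective strictly semistable scheme $\cY$ over the
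integers of a finite extension of $k$, with generic fibre $Y$, an action of a
finite group $\Phi$ on $\cY$ over the integers of $k$, and a $\Phi$-invariant
alteration $Y\to X$, such that
\begin{itemize}
\item $k(Y)^\Phi$ is purely inseparable over $k(X)$;
\item distinct components of the special fibre in the same $\Phi$-orbit are
disjoint.
\end{itemize}
If $X$ itself has a projective strictly semistable model, one can take $\Phi=1$,
and the quotient step below is not needed.

Let $\Delta'$ be the dual complex of the special fibre $\bigcup D_v$. It has a
simplex $\tau$ for each connected component $Z_\tau$ of an intersection of the
$D_v$. Choose an ample line bundle $H$ on $\cY$ with $\Phi$-invariant class, and
put
\[
d(e)=Z_e\cdot H^{n-1},\qquad a(\sigma)=Z_\sigma\cdot H^{n-2},\qquad
c(e,e')=(Z_e\cdot Z_{e'}\cdot H^{n-2})_{D_v}.
\]
For $n=1$ there are no triangles, and we put $c=0$. Property (P1) is
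transversality. If $e$ joins $v$ to $w$, the normal bundle of $Z_e$ in $D_v$ is
the restriction of $\mathcal O(D_w)$, and vice versa. The remaining components
cut out $\sum_{\sigma\supset e}Z_\sigma$ on $Z_e$. As the special fibre is a
principal divisor, (P2) follows. Property (P3) is the Hodge index theorem for the
divisor $\sum x_eZ_e$ on $D_v$. Over the algebraic closure of the residue field
it is applied to each of the conjugate components of $D_v$.

The vertices of any simplex of $\Delta'$ lie in distinct $\Phi$-orbits. Hence
$\Delta=\Delta'/\Phi$ is a complex of the kind considered, and its simplices are
the orbits of simplices. Define $d$ and $a$ on $\Delta$ by summing over orbits.
For orbits $\epsilon,\epsilon'$ of oriented edges, let $c(\epsilon,\epsilon')$ be
the sum of $c(e,e')$ over the pairs $e\in\epsilon$, $e'\in\epsilon'$ with a
common origin. No triangle has two sides in one orbit, so (P1) and (P2) follow by
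summation. For (P3), pull $x$ back to each vertex in the given orbit. The linear
and quadratic forms take the same values at all of these vertices, and (P3) for
$\Delta'$ applies.

Finally, choose a dense open $U\subset X$ with preimage $U'\subset Y$ such that
$U'/\Phi\to U$ is finite, surjective and radicial. Then $U^\an$ is homeomorphic
to $U'^{\,\an}/\Phi$. Berkovich's strong deformation retraction of $Y^\an$ onto
$\Delta'$ commutes with $\Phi$ and preserves $U'^{\,\an}$, which contains
$\Delta'$ [Be, \S\S5 and 8]. Thus $U^\an$ is homotopy equivalent to $\Delta$.
Since $X$ is smooth, $U^\an$ is also homotopy equivalent to $X^\an$
[HL, \S12.2 and \S14.1]. \hfill$\Box$

\medskip
A polarization lifts to every covering. So from now on $\Gamma=\pi_1(\Delta)$ for
a polarized complex $\Delta$, with universal covering $\tilde\Delta$.

Let $\Gamma$ act isometrically on a Hadamard manifold $N$, and let $h$ be an
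equivariant map from the vertices of $\tilde\Delta$ to $N$. For an edge $e$ from
$v$ to $w$, put $A_e=\exp_{h(v)}^{-1}h(w)\in T_{h(v)}N$. The {\sl energy} of $h$
is $\sum d(e)|A_e|^2$, summed over the unoriented edges of $\Delta$. It is
critical exactly when
\begin{equation}\label{harm}
\sum_{e\in E_v}d(e)A_e=0\qquad\mbox{for all } v,
\end{equation}
and we then call $h$ {\sl harmonic}.

\medskip
{\bf Claim 2}\quad {\sl Let $h$ be harmonic. If $e,e'\in E_v$ are sides of a
triangle, then $A_e$ and $A_{e'}$ are linearly dependent or span a plane of
sectional curvature zero. Moreover
\begin{equation}\label{pluri}
\sum_{e'\in E_v}c(e,e')A_{e'}=0\qquad\mbox{for all } e\in E_v .
\end{equation}}

{\sl Proof of Claim 2}\quad Put
$Q_v=\sum_{e,e'\in E_v}c(e,e')\langle A_e,A_{e'}\rangle$. This depends only on
the image of $v$ in $\Delta$. Applying (P3) to each coordinate in an orthonormal
basis of $T_{h(v)}N$ gives $Q_v\le0$.

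Let $e,e'\in E_v$ be sides of a triangle $\sigma$ with third side $e''$. The
exponential map does not decrease distances, so $|A_e-A_{e'}|\le|A_{e''}|$. That
is,
\begin{equation}\label{cos}
2\langle A_e,A_{e'}\rangle\ge|A_e|^2+|A_{e'}|^2-|A_{e''}|^2 .
\end{equation}
Summed over the three corners of $\sigma$, the right side becomes
$\sum_{e\subset\sigma}|A_e|^2$. With (P1) and (P2) we obtain, summing over the
vertices, unoriented edges and triangles of $\Delta$,
\[
0\ \ge\ \sum_vQ_v\ \ge\
\sum_e\bigl(c(e,e)+c(\bar e,\bar e)\bigr)|A_e|^2
+\sum_\sigma a(\sigma)\sum_{e\subset\sigma}|A_e|^2\ =\ 0 .
\]
Hence every $Q_v$ vanishes, and (P3) gives (\ref{pluri}). Also (\ref{cos}) is
always an equality. By the flat triangle lemma [BH, II.2.9], the images of the
vertices of $\sigma$ span a totally geodesic Euclidean triangle, possibly
degenerate. \hfill$\Box$

\medskip
We now take $N=G/K$. Let $\cC$ be the space of flat $G$-connections on $\Delta$.
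These are the families $g=(g_e)$ in $G$ with $g_{\bar e}=g_e^{-1}$ and
$g_{01}g_{12}=g_{02}$ for every triangle with vertices $0,1,2$. The group $G^V$
acts by $(\gamma\cdot g)_e=\gamma_vg_e\gamma_w^{-1}$, where $e$ runs from $v$ to
$w$. Trivializing along a maximal tree gives a homeomorphism
$\cC\cong G^{|V|-1}\times\Hom(\Gamma,G)$, under which the $G^V$-orbits are the
preimages of the conjugacy classes. So we have a quotient map
$\pi:\cC\to M(\Gamma,G)$.

Write
\[
g_e=\exp(A_e)u_e,\qquad A_e\in\fp,\quad u_e\in K .
\]
On $\tilde\Delta$ we have $g_e=\phi_v^{-1}\phi_w$ for an equivariant map $\phi$
from the vertices to $G$. The vectors attached above to $h(v)=\phi_vo$ are the
translates of the $A_e$ by $\phi_v$. Accordingly we put
$\cE(g)=\sum d(e)|A_e|^2$, and let $\cH\subset\cC$ be the closed set of
connections satisfying (\ref{harm}). The function $\cE$ is proper on $\cC$ and
invariant under $K^V$. The next claim is the usual Kempf--Ness argument, compare
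[RS].

\medskip
{\bf Claim 3}\quad {\sl The map $\pi$ induces a homeomorphism
$\cH/K^V\to M(\Gamma,G)$.}

\medskip
{\sl Proof of Claim 3}\quad For $g\in\cC$ and $\xi\in\fp^V$ consider
\[
F_\xi(s)=\cE(\exp(-s\xi)\cdot g)
=\sum_e d(e)\dist\bigl(\exp(s\xi_v)o,\ g_e\exp(s\xi_w)o\bigr)^2 .
\]
This function is convex, and $g\in\cH$ if and only if $F_\xi'(0)=0$ for all
$\xi$. The second variation formula gives
\[
F_\xi''(0)=2\sum_ed(e)\int_0^1\bigl(|J_e'|^2+|[A_e,J_e]|^2\bigr),
\]
where $J_e:[0,1]\to\fp$ is the Jacobi field along the geodesic from $o$ to
$g_eo$, in a parallel frame, with $J_e(0)=\xi_v$ and $J_e(1)=\Ad(u_e)\xi_w$. If
$F_\xi$ is constant on $[0,1]$, it follows that $\xi_v=\Ad(u_e)\xi_w$ and
$[A_e,\xi_v]=0$ for all $e$. Then $\exp(\xi)$ fixes $g$.

Suppose that $g$ and $g'=\kappa\exp(-\xi)\cdot g$ both lie in $\cH$, with
$\kappa\in K^V$. Then $F_\xi'(0)=F_\xi'(1)=0$, so $F_\xi$ is constant on $[0,1]$
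and $g'=\kappa\cdot g$. Thus each $G^V$-orbit meets $\cH$ in at most one
$K^V$-orbit.

Next we show that the orbit of any $g\in\cH$ is closed. Let $\gamma_i\cdot g$
converge, with $\gamma_i=\kappa_i\exp(-\xi_i)$. Choose $\gamma_i$ in its coset
modulo the stabilizer of $g$ so that $|\xi_i|=\dist(\gamma_i^{-1}o,o)$ is
minimal, the distance being taken in $(G/K)^V$. Suppose that $|\xi_i|\to\infty$
and $\xi_i/|\xi_i|\to\xi$ along a subsequence. By convexity $F_\xi$ is bounded on
$[0,\infty)$, hence constant there, and so $\exp(\xi)$ fixes $g$. But the
distance attached to $\gamma_i\exp(\xi)$ is
\[
\dist(\exp(\xi_i)o,\exp(\xi)o)\le|\xi_i|-1
+\dist(\exp(\xi_i/|\xi_i|)o,\exp(\xi)o),
\]
which contradicts minimality for large $i$. So the $\gamma_i$ are bounded and the
limit lies in the orbit.

On the closure of any orbit, $\cE$ attains a minimum, at a point of $\cH$.
Together with the above, this shows that $\cH/K^V\to M(\Gamma,G)$ is a continuous
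bijection, and that $\cE(y)\le\cE(z)$ whenever $y\in\cH$ and $\pi(y)=\pi(z)$.

It remains to see that this map is closed. Let $B\subset\cH$ be closed, and let
$z_i\to z$ in $\cC$ with $\pi(z_i)=\pi(y_i)$, $y_i\in B$. The $y_i$ have bounded
energy, so a subsequence converges to some $y\in B$. Since $M(\Gamma,G)$ is
Hausdorff, $\pi(z)=\pi(y)$. Thus $\pi^{-1}\pi(B)$ is closed. \hfill$\Box$

\medskip
{\sl Proof of a)}\quad We assert that $\cH$ is the set of pairs $(u,A)$ with the
following properties.
\begin{itemize}
\item[(i)] $u$ is a flat $K$-connection.
\item[(ii)] $A$ is a cocycle with values in $\fp_u$, that is,
$A_{\bar e}=-\Ad(u_e)^{-1}A_e$ and $A_{01}+\Ad(u_{01})A_{12}=A_{02}$, and it
satisfies (\ref{harm}).
\item[(iii)] $[A_{01},A_{02}]=0$ for every triangle.
\end{itemize}
Indeed, for $g\in\cH$, property (iii) follows from Claim 2 and the curvature
formula. Given (iii), we have
\begin{equation}\label{polar}
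g_{01}^{-1}g_{02}
=\exp\bigl(\Ad(u_{01})^{-1}(A_{02}-A_{01})\bigr)\,u_{01}^{-1}u_{02}.
\end{equation}
By uniqueness of the polar decomposition, this equals $g_{12}$ if and only if the
triangle relations in (i) and (ii) hold. The relations for $\bar e$ are
equivalent to $g_{\bar e}=g_e^{-1}$ in the same way. This proves the assertion.

Fix $u$. Condition (\ref{harm}) says that $A$ is orthogonal to the coboundaries
for the inner product with weights $d(e)$. So the $A$ satisfying (ii) correspond
bijectively to the classes $\alpha\in H^1(\Delta,\fp_u)=H^1(\Gamma,\fp_u)$. The
class $[\alpha\cup\alpha]$ is represented by the alternating $2$-cochain
\[
\omega_{012}=[A_{01},\Ad(u_{01})A_{12}]=[A_{01},A_{02}] .
\]
As $H^2(\Gamma,\fk_u)$ injects into $H^2(\Delta,\fk_u)$, it remains to prove that
$\omega=0$ if $\omega$ is a coboundary.

On $\tilde\Delta$ the cocycle $A$ is the coboundary of a harmonic map to the
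Euclidean space $\fp$, equivariant for an affine isometric action of $\Gamma$. So
(\ref{pluri}) holds by Claim 2. For a triangle $\sigma\supset e$, let $e_\sigma$
be its other side at the origin of $e$. Then
\[
\sum_{\sigma\supset e}a(\sigma)[A_e,A_{e_\sigma}]
=\Bigl[A_e,\sum_{e'}c(e,e')A_{e'}\Bigr]=0 .
\]
For every $1$-cochain $\beta$ with values in $\fk_u$ this gives
\[
\sum_\sigma a(\sigma)\langle(\delta\beta)_\sigma,\omega_\sigma\rangle
=\sum_e\Bigl\langle\beta_e,
\sum_{\sigma\supset e}a(\sigma)[A_e,A_{e_\sigma}]\Bigr\rangle=0 .
\]
If $\omega=\delta\beta$, we conclude that $\omega=0$. Now a) follows from
Claim 3.

\medskip
{\sl Proof of b)}\quad Conditions (i)--(iii) are preserved by
$(u,A)\mapsto(u,sA)$. This map is continuous in all variables and commutes with
$K^V$. The locus $A=0$ in $\cH/K^V$ is $\Hom(\Gamma,K)/K$. Apply Claim 3.

\medskip
{\sl Proof of c)}\quad Represent the closed class by $(u,A)\in\cH$. If $A\ne0$,
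the points $(u,sA)\in\cH$ with $s>0$ have distinct energies. By Claim 3 they lie
in distinct orbits. Letting $s\to1$ shows that the class is not open.

If $\Gamma$ has property (T), then $H^1$ vanishes for all orthogonal
representations. By a), every semisimple representation is then orthogonal for
some inner product. Extensions between such representations split, again by the
vanishing of $H^1$. So every representation is semisimple.

\medskip
{\sl Proof of d)}\quad Take a sequence $h_i$ of equivariant maps whose energies
tend to the infimum, and fix a vertex $v$. Each element of $\Gamma$ moves the
points $h_i(v)$ by a bounded amount. If these points were unbounded, a
subsequence would converge to a fixed point at infinity. So a subsequence of the
$h_i$ converges to a harmonic map $h$.

By Claim 2, $h$ sends the vertices of each triangle into a geodesic. Extend $h$
affinely over the $2$-skeleton of $\tilde\Delta$. Its image $W$ is the union of
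the geodesic segments $h(e)$. They fall into finitely many orbits of the discrete
group $\rho(\Gamma)$, and any two of them meet in a segment, a point or not at
all. Hence $W$ is a connected locally finite graph, on which $\rho(\Gamma)$ acts
properly and cocompactly.

Let $F$ be the group of pairs consisting of an element of $\rho(\Gamma)$ and a
lift of it to the universal covering tree $\tilde W$. This is an extension of
$\rho(\Gamma)$ by $\pi_1(W)$. It acts properly and cocompactly on $\tilde W$, so
it is finitely generated and virtually free. The $2$-skeleton of $\tilde\Delta$
is simply connected, so $h$ lifts to a map $\tilde h$ into $\tilde W$. For
$\gamma\in\Gamma$ there is a unique $\tau(\gamma)\in F$ over $\rho(\gamma)$ with
$\tilde h\circ\gamma=\tau(\gamma)\circ\tilde h$. The homomorphism
$\tau:\Gamma\to F$ is the required factorization.

For a map to a closed negatively curved manifold, $\rho(\Gamma)$ is torsion-free.
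If it fixes a point at infinity, it is cyclic. Otherwise $F$ is torsion-free and
therefore free. In both cases $\rho$ factors through a free group. The last
assertion follows because the target is aspherical. \hfill$\Box$

\medskip
For Theorem 3 we need one more result.

\medskip
{\bf Theorem} ([CDY, Theorem H]; compare [JZ], [LR])\quad {\sl Let $Y$ be a
smooth complex quasi-projective variety, and let $\varrho$ be a semisimple
representation of $\pi_1(Y)$ over a non-archimedean local field of characteristic
zero. Let $T\subset Y$ be connected and Zariski closed. If $\varrho$ is bounded
on the fundamental group of the normalization of each irreducible component of
$T$, then it is bounded on $\pi_1(T)$.}

\medskip
{\sl Proof of Theorem 3\,a)}\quad The irreducible rigid representations of
$\pi_1(X_t)$ in $G$ are isolated points of a variety defined over $\mathbb Q$. So
they form finitely many classes, and we may assume that $\rho$ has values in
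$GL_m(L)$ for a number field $L$. Every Galois conjugate of $\rho$ is rigid and
factors through $\Gamma$, so it is also rigid for $\Gamma$. By Theorem 2\,c),
$\rho(\Gamma)$ is bounded at all infinite places of $L$.

Shrink $S$ so that $f$ is smooth over $S\setminus\{0\}$. The group
$\pi_1(S\setminus\{0\})$ permutes the finitely many rigid classes. Hence the
class of $\rho$ is invariant over some finite \'etale covering of
$S\setminus\{0\}$. Add to this covering one point $0'$ over $0$, and call the
resulting smooth curve $S'$. Let $\cX'$ be a projective resolution of
$\cX\times_SS'$ which is an isomorphism away from the fibre $T$ over $0'$.

The group $\pi_1(X_t)$ is a normal subgroup of $\pi_1(\cX'\setminus T)$. By the
Skolem--Noether theorem there is a unique homomorphism
$\bar\rho:\pi_1(\cX'\setminus T)\to PGL_m(L)$ such that
\[
\rho(\gamma x\gamma^{-1})=\bar\rho(\gamma)\rho(x)\bar\rho(\gamma)^{-1}
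\qquad\mbox{for all } x\in\pi_1(X_t).
\]
Let $U\subset\cX'$ be the preimage of a small disc about $0'$. It retracts onto
$T$. It also maps to a neighbourhood of $X_0$ which retracts onto $X_0$, and so
$\rho$ extends to $\pi_1(U)$ through $\pi_1(X_0)\to\Gamma$. By uniqueness, this
extension agrees projectively with $\bar\rho$ on $\pi_1(U\setminus T)$. By van
Kampen's theorem, $\bar\rho$ extends to $\pi_1(\cX')$.

The image of $\bar\rho$ contains an irreducible subgroup, so $\Ad\bar\rho$ is
semisimple. The fibre $T$ is connected. Each of its components maps into some
$D_v$ and therefore carries trivial monodromy. By the theorem just quoted, the
image of $\pi_1(T)$, which is $\Ad\rho(\Gamma)$, is bounded at every finite place
of $L$. Being finitely generated, this group is integral at almost all places. So
it is discrete and bounded in the adelic group, hence finite. Since $\det\rho$
has finite order, $\rho(\Gamma)$ is finite.

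\medskip
{\sl Proof of b)}\quad Let $\Pi$ be the kernel of $\pi_1(X_t)\to\Gamma$, and let
$\tilde X_t$ and $\tilde X_0$ be the $\Gamma$-coverings of $X_t$ and $X_0$. The
components of $\tilde X_0$ are copies of the $D_v$, and its dual complex is
$\tilde\Delta$. As $b_1(D_v)=0$ and $\tilde\Delta$ is simply connected, the
Mayer--Vietoris spectral sequence gives $H^1(\tilde X_0,\C)=0$.

We use the collapsing map $q:\tilde X_t\to\tilde X_0$ [Cl]. It is proper. Over a
point of the open stratum of a simplex $\tau$, where $f=\prod_{v\in\tau}z_v$ in
local coordinates, its fibre is the torus
$\{(\arg z_v)_{v\in\tau}:\sum\arg z_v=\arg t\}$. For an edge $e$ of
$\tilde\Delta$ from $v$ to $w$, let $\mu_e\in H_1(\tilde X_t)$ be the class of
the circle on which $\arg z_w$ increases and $\arg z_v$ decreases. These circles
generate the first homology of each fibre, and
\[
\mu_{\bar e}=-\mu_e,\qquad \mu_{01}+\mu_{12}=\mu_{02}.
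\]
The classes $\mu_{01}$ and $\mu_{02}$ lie in a common torus, so they are
represented by commuting elements of $\Pi$. By the Leray spectral sequence for
$q$, a homomorphism $\Pi\to\C$ which vanishes on all $\mu_e$ is zero.

The open stratum of $D_v$ lifts to $\tilde X_t$, and there $\mu_e$ is the class
of a small loop around $Z_e$. Take the bundle $H$ of Claim 1 very ample. A
general curve in $D_v$ of class $H^{n-1}$ meets each $Z_e$ transversally in
$d(e)$ points, away from the smaller strata. Removing these points from the curve
shows that $\sum_{e\in E_v}d(e)\mu_e=0$.

Suppose now that $\rho$ is rigid for $\Gamma$ but not for $\pi_1(X_t)$. By curve
selection there is a holomorphic arc $\rho_s$ in $\Hom(\pi_1(X_t),G)$ with
$\rho_0=\rho$ and $\rho_s$ not conjugate to $\rho$ for $s\ne0$. The $\rho_s$
cannot all be trivial on $\Pi$. So there is $j\ge1$ with
\[
\rho_s(\nu)=1+s^j\varphi(\nu)+O(s^{j+1})\qquad(\nu\in\Pi),
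\]
where $\varphi:\Pi\to\fsl_m(\C)$ is a nonzero homomorphism, equivariant for
$\Ad\rho$. If $\nu$ and $\nu'$ commute, so do $\varphi(\nu)$ and $\varphi(\nu')$.
Thus $R_e=\varphi(\mu_e)$ is a nonzero cocycle on $\Delta$ with coefficients in
$\Ad\rho$, which satisfies (\ref{harm}) and (iii).

By Theorem 2\,c), $\rho$ is given by a flat unitary connection $u$. Hence $R$,
being nonzero and harmonic, is not a coboundary. Computation (\ref{polar}) shows
that $\exp(sR_e)u_e$ is a flat connection for every $s\in\C$. This is a
deformation of $\rho$ as a representation of $\Gamma$, and its derivative at
$s=0$ is the nonzero class of $R$. That contradicts rigidity. So $\rho$ is rigid
for $\pi_1(X_t)$, and a) applies.

If $\Gamma$ has property (T), then by Theorem 2\,c) every complex representation
is a sum of irreducible unitary ones. These are rigid and have determinant of
finite order, so they have finite image. A lattice in $PGL_n(\mathbb Q_p)$,
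$n\ge3$, is infinite, has property (T) and is linear over $\C$. It is therefore
excluded. \hfill$\Box$

\section{References}

\begin{description}
\item[{[Be]}] Berkovich, V.: Smooth $p$-adic analytic spaces are locally
contractible. {\sl Invent. Math. 137 (1999), 1--84.}

\item[{[BH]}] Bridson, M. and Haefliger, A.: Metric spaces of non-positive
curvature. {\sl Springer, 1999.}

\item[{[C1]}] Cartwright, D.: Combinatorial tropical surfaces.
{\sl arXiv:1506.02023.}

\item[{[C2]}] Cartwright, D.: On dual complexes of degenerations. {\sl Preprint.}

\item[{[CDY]}] Cadorel, B., Deng, Y. and Yamanoi, K.: Hyperbolicity and
fundamental groups of complex quasi-projective varieties.
{\sl arXiv:2212.12225; see also Part II, arXiv:2512.15367.}

\item[{[Cl]}] Clemens, C.H.: Degeneration of K\"ahler manifolds.
{\sl Duke Math. J. 44 (1977), 215--290.}

\item[{[Co]}] Corlette, K.: Flat $G$-bundles with canonical metrics.
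{\sl J. Differential Geom. 28 (1988), 361--382.}

\item[{[CT]}] Carlson, J. and Toledo, D.: Harmonic mappings of K\"ahler manifolds
to locally symmetric spaces. {\sl Publ. Math. IHES 69 (1989), 173--201.}

\item[{[dJ]}] de Jong, A.J.: Families of curves and alterations.
{\sl Ann. Inst. Fourier 47 (1997), 599--621.}

\item[{[EG]}] Esnault, H. and Groechenig, M.: Cohomologically rigid local systems
and integrality. {\sl Selecta Math. 24 (2018), 4279--4292.}

\item[{[FL]}] Florentino, C. and Lawton, S.: The topology of moduli spaces of
free group representations. {\sl Math. Ann. 345 (2009), 453--489.}

\item[{[G]}] Garland, H.: $p$-adic curvature and the cohomology of discrete
subgroups of $p$-adic groups. {\sl Ann. of Math. 97 (1973), 375--423.}

\item[{[HL]}] Hrushovski, E. and Loeser, F.: Non-archimedean tame topology and
stably dominated types. {\sl Ann. of Math. Studies 192, 2016.}

\item[{[IN]}] Izeki, H. and Nayatani, S.: Combinatorial harmonic maps and
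discrete-group actions on Hadamard spaces.
{\sl Geom. Dedicata 114 (2005), 147--188.}

\item[{[JZ]}] Jost, J. and Zuo, K.: Representations of fundamental groups of
algebraic manifolds and their restrictions to fibers of a fibration.
{\sl Math. Res. Lett. 8 (2001), 569--575.}

\item[{[KK]}] Kapovich, M. and Koll\'ar, J.: Fundamental groups of links of
isolated singularities. {\sl J. Amer. Math. Soc. 27 (2014), 929--952.}

\item[{[LR]}] Lasell, B. and Ramachandran, M.: Observations on harmonic maps and
singular varieties. {\sl Ann. Sci. \'Ecole Norm. Sup. 29 (1996), 135--148.}

\item[{[Ma]}] Margulis, G.A.: Discrete subgroups of semisimple Lie groups.
{\sl Springer, 1991.}

\item[{[Mu]}] Mustafin, G.A.: Nonarchimedean uniformization.
{\sl Math. USSR Sbornik 34 (1978), 187--214.}

\item[{[P]}] Payne, S.: Topology of nonarchimedean analytic spaces and relations
to complex algebraic geometry. {\sl Bull. Amer. Math. Soc. 52 (2015), 223--247.}

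\item[{[R]}] Richardson, R.W.: Conjugacy classes of $n$-tuples in Lie algebras
and algebraic groups. {\sl Duke Math. J. 57 (1988), 1--35.}

\item[{[RS]}] Richardson, R.W. and Slodowy, P.: Minimum vectors for real
reductive algebraic groups. {\sl J. London Math. Soc. 42 (1990), 409--429.}

\item[{[S]}] Simpson, C.: Higgs bundles and local systems.
{\sl Publ. Math. IHES 75 (1992), 5--95.}

\item[{[V]}] Vidal, I.: Th\'eorie de Brauer et conducteur de Swan.
{\sl J. Algebraic Geom. 13 (2004), 349--391.}

\item[{[W]}] Wang, M.-T.: A fixed point theorem of discrete group actions on
Riemannian manifolds. {\sl J. Differential Geom. 50 (1998), 249--267.}

\item[{[Z]}] Zheng, W.: Sur l'ind\'ependance de $l$ en cohomologie $l$-adique sur
les corps locaux. {\sl Ann. Sci. \'Ecole Norm. Sup. 42 (2009), 291--334.}
\end{description}

\end{document}
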